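\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\R{\mathbb{R}}
\def\C{\mathcal{C}}
\def\bu{\mathbf{u}}
\def\bw{\mathbf{w}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Optimal bounds and frozen interfaces]{Optimal uniform bounds and frozen
interfaces in parabolic competition-fractional diffusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the limit $\beta\to+\infty$ for nonnegative solutions of
\[
\partial_tu_i+Lu_i=f_i-\beta u_i\sum_{j\neq i}a_{ij}u_j^2,\qquad i=1,\dots,k,
\]
where $L$ is $(-\Delta)^s$ or any nondegenerate symmetric $2s$-stable operator,
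and we show that $s=1/2$ is a sharp threshold. For $s>1/2$, bounded solutions are
$\C^{0,s}$ in space and $\C^{0,1/2}$ in time, uniformly in $\beta$. The exponent
$s$ is optimal, and the limits obey a reflection law. For $s\le1/2$ there is no
uniform modulus of continuity, and the interfaces freeze: in the limit each
species keeps its initial territory forever. We also find the rate of freezing.
For stationary solutions the uniform $\C^{0,s}$ bound holds for all $s\in(0,1)$.
\end{abstract}

\maketitle

\section{Introduction}

We consider the system
\[
\partial_tu_i+Lu_i=f_i-\beta u_i\sum_{j\neq i}a_{ij}u_j^2,\qquad u_i\ge0,
\qquad i=1,\dots,k,\leqno (P)_\beta
\]
in dimension $N\ge2$. The constants $a_{ij}>0$ need not be symmetric. The terms
$f_i=f_i(x,t)$ are bounded and measurable, so they may depend on $\beta$ and on the
solution. The diffusion is
\[
Lu(x)=\mathrm{pv}\!\int_{\R^N}\big(u(x)-u(x+h)\big)\,K(dh),\qquad
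K(dh)=\frac{dr\,d\sigma(\omega)}{r^{1+2s}},\quad h=r\omega,
\]
where $s\in(0,1)$ and $\sigma$ is a finite even measure on the unit sphere, not
concentrated on a hyperplane. The uniform measure gives $(-\Delta)^s$. As
$\beta\to+\infty$ the densities segregate. One would like to know which estimates
are uniform in $\beta$, and how the interfaces between the species behave.

For the Laplacian, uniform H\"older bounds were proved in \cite{nttv} for
stationary solutions and in \cite{dwz1} for the evolution. The stationary
Lipschitz bound is in \cite{sz}, and the limit equation in \cite{dwz2}. The
fractional theory began with Terracini, Verzini and Zilio. For stationary
solutions, with $L=(-\Delta)^s$ and $a_{ij}=a_{ji}$, they obtained uniform
$\C^{0,\alpha}$ bounds for all $\alpha<1/2$ when $s=1/2$ \cite{tvz1}, and for small
$\alpha$ in general \cite{tvz2}. In \cite{tvz2} they identified two obstacles to the
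exponent $s$. One is the unknown exponent in the Alt--Caffarelli--Friedman formula
(see also \cite{ttv}). The other is the self-segregated profile $|x_1|^{2s-1}$,
which exists for $s>1/2$. Stationary segregated profiles are studied in
\cite{tz,dt}, and other nonlocal competition models in \cite{vz,am}. We know of no
earlier uniform H\"older estimate for the evolution $(P)_\beta$.

For $z=(x,t)$ and $r>0$ we write
\[
\|z\|=\max\{|x|^s,|t|^{1/2}\},\qquad r\cdot z=(r^{1/s}x,r^2t),
\]
\[
Q_r=\{\|z\|<r,\ t\le0\},\qquad Q_r(z)=z+Q_r,\qquad S_r=\R^N\times(-r^2,0].
\]
The word \emph{Lipschitz}, for functions of $z$, refers to the distance
$\|z-z'\|$. Solutions are meant in the sense of distributions, and are continuous
where the equation holds.

\begin{theorem}[Optimal uniform bounds]\label{thm:bound}
Let $\bu$ solve $(P)_\beta$ in $Q_1$, with $0\le u_i\le M$ in $S_1$ and
$|f_i|\le M$. Assume either that $s>1/2$, or that $s\in(0,1)$ and $\bu$ does not
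depend on $t$. Then
\[
|\bu(x,t)-\bu(x',t')|\le CM\big(|x-x'|^s+|t-t'|^{1/2}\big)\qquad\text{in }Q_{1/2},
\]
where $C$ depends only on $L$ and $(a_{ij})$.
\end{theorem}

The exponent $s$ cannot be raised (Remark \ref{rem:sharp}). The stationary case
settles, for nonnegative densities, the optimal regularity question of
\cite{tvz2}. Under the same assumptions, as $\beta\to+\infty$ a subsequence converges
locally uniformly in $Q_1$, and the limit satisfies $u_iu_j=0$ for $i\ne j$ by
\eqref{eq:overlap} below. The next result is the free boundary condition.

\begin{theorem}[Reflection law]\label{thm:law}
Let $s>1/2$, let $\bu$ be such a limit, and let $z_0\in Q_1$. Suppose that, along a
sequence $r\to0$ and locally uniformly in $\{t\le0\}$,
\[
r^{-1}\bu(z_0+r\cdot z)\to\big(p_1(x\cdot e)_+^s,\ p_2(x\cdot e)_-^s,\ 0,\dots,0\big),
\]
where $|e|=1$ and $p_1,p_2\ge0$. Then $a_{21}p_1^2=a_{12}p_2^2$.
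\end{theorem}

For $s\le1/2$ the evolution is of a different nature. Consider the Cauchy problem
for $(P)_\beta$ in $\R^N\times(0,\infty)$ under the following assumption.
\begin{itemize}
\item[(C)] $f_i=F_i(u_i)$, with $F_i$ Lipschitz on $[0,1]$ and
$F_i(0)=0\ge F_i(1)$. The initial data $u_i^0\colon\R^N\to[0,1]$ are continuous,
and the sets $\Omega_i=\{u_i^0>0\}$ are pairwise disjoint.
\end{itemize}
It has a unique continuous solution $\bu_\beta$ with values in $[0,1]^k$.

\begin{theorem}[Frozen interfaces]\label{thm:frozen}
Let $s\le1/2$ and assume {\rm(C)}. Every sequence $\beta\to+\infty$ has a subsequence
along which $\bu_\beta$ converges locally uniformly in
$\bigcup_j\Omega_j\times[0,\infty)$. At every time, the limit $u_i$ is positive in
$\Omega_i$ and zero in $\Omega_j$ for $j\ne i$. If $\R^N\setminus\bigcup_j\Omega_j$
has measure zero, the limit solves the decoupled problems
\[
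\partial_tu_i+Lu_i=F_i(u_i)\ \text{ in }\Omega_i\times(0,\infty),\qquad
u_i=0\ \text{ a.e. outside }\Omega_i,\qquad u_i(\cdot,0)=u_i^0 .
\]
\end{theorem}

Thus no species yields any ground in the limit, however weak it is.

\begin{corollary}[No uniform modulus of continuity]\label{cor:fail}
Let $s\le1/2$, $k=2$ and $f_i=0$. There are $\beta_n\to\infty$ and solutions $\bu_n$
of $(P)_{\beta_n}$ in $\R^N\times(0,\infty)$, with values in $[0,1]^2$, such that
$u_{1,n}(0,t)\to0$ and $u_{1,n}(x,t)\to1$ for all $t>0$ and $x\ne0$.
\end{corollary}

For finite $\beta$ the interfaces do move, slowly. Set
\[
\vartheta_s=\frac{1-2s}{4s},\qquad
\nu_\beta=\frac1{\log\beta}\ \text{ if }s=\tfrac12,\qquad
\nu_\beta=\beta^{-\vartheta}\ \text{ if }s<\tfrac12 .
\]

\begin{theorem}[Rate of freezing]\label{thm:rate}
Let $s\le1/2$. Assume {\rm(C)}, that each $Lu_j^0$ is bounded above in the sense of
distributions, and that $u_1^0\ge\mu(1-|x|^2)_+^s$ for some $\mu>0$.
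\begin{enumerate}
\item Let $T>0$, and let $0<\vartheta<\vartheta_s$ if $s<1/2$. There is $C$ such that,
for large $\beta$, we have $u_{1,\beta}>\max_{j\ne1}u_{j,\beta}$ in
$B_{1-C\nu_\beta}\times[0,T]$.
\item Let $k=2$, $F_i=0$, and let $\vartheta>\vartheta_s$ if $s<1/2$. There are $c>0$
and data as above, with $\Omega_1=B_1$ and $\Omega_2=\R^N\setminus\overline B_1$,
such that $u_{1,\beta}(\cdot,1)>u_{2,\beta}(\cdot,1)$ in $B_{1+c\nu_\beta}$ for large
$\beta$.
\end{enumerate}
\end{theorem}

The proofs use neither an extension problem nor a frequency formula. They start from
the pointwise bound $\beta u_iu_j^3\le C$, valid for every $s$, which we derive from
the path decomposition of Sparre Andersen and Feller \cite{sa,fe}. This bound
decouples the system. With $\eps$ of order $\beta^{-1/4}$, each component satisfies
\begin{equation}\label{eq:g}
|\partial_tu+Lu|\le C\big(1+g_\eps(u)\big),\qquad
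g_\eps(u):=\frac{\eps}{(u+\eps)^2},
\end{equation}
an inequality of the type met in flame propagation \cite{cv,pss}. We study it with
barriers built from powers of a distance $d$, in the spirit of \cite{rs}.

The threshold appears in these barriers. Moving the profile $d^s$ produces a term of
order $d^{s-1}$, while the natural size of $L$ on such a profile is $d^{-s}$. For
$s>1/2$ the motion is of lower order, and a steep front can advance at any speed. For
$s\le1/2$ it is not, and a receding front becomes too steep to be absorbed. The
dependence of the exponent on the speed at $s=1/2$ is known from the obstacle problem
\cite{fr2}. Theorem \ref{thm:law} comes from sliding \cite{bn} a solution against its
mirror image; moving planes were applied to the one-dimensional stationary system in
\cite{ww}. We do not treat sign-changing solutions, which \cite{tvz1,tvz2} allow, nor
the regularity of the moving interface.

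\section{Barriers and a product estimate}

We write $H=\partial_t+L$. All functions to which $H$ is applied are Borel on a slab
$\R^N\times(t_1,t_2]$, and are $O(1+|x|^s)$ locally uniformly in $t$. Open sets are
relative to the slab.

\subsection{Linear tools}
Let $X_\rho$ be the L\'evy process generated by $-L$. It has a density, since the
symbol of $L$ is comparable to $|\xi|^{2s}$. If $U$ and $G$ are bounded, $\lambda>0$
and $HU+\lambda U\le G$ in $\{t<t_2\}$, then mollification and Duhamel's formula give
\begin{equation}\label{eq:duhamel}
U(x,t)\le\int_0^\infty e^{-\lambda\rho}\,\mathbb E\,G(x+X_\rho,t-\rho)\,d\rho
\qquad\text{a.e.}
\end{equation}
In particular, if $U$ is bounded, $HU\le0$ and $U=0$ for early times, then $U\le0$
(consider $e^{-t}U$).

\begin{lemma}\label{lem:kato}
Let $Hw\le G$ in an open set $D$, with $G$ locally bounded.
\begin{enumerate}
\item If $w\le0$ outside a compact subset of $D$, then $w^+$, extended by zero to
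earlier times, satisfies $Hw^+\le G\one_{\{w>0\}}$ in $\{t<t_2\}$.
\item Let $w$ and $G$ be continuous near $z_0\in D$. Let $\psi$ be continuous, and
$\C^2$ near $z_0$. If $w\le\psi$ for $t\le t_0$, with equality at $z_0$, then
$H\psi(z_0)\le G(z_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Phi$ be smooth, convex, Lipschitz and zero on $(-\infty,0]$. Mollifications
$\tilde w$ of $w$ satisfy $H\Phi(\tilde w)\le\Phi'(\tilde w)H\tilde w$. Letting
$\tilde w\to w$ and then $\Phi'\nearrow\one_{(0,\infty)}$ gives (1).

If (2) fails, then $H(w-\psi)\le-c<0$ in some $Q_r(z_0)$. Let $\zeta$ be a small smooth
bump, positive at $z_0$ and supported close to it. By (1) and \eqref{eq:duhamel},
$(w-\psi+\zeta)^+$ vanishes for $t\le t_0$. This is false at $z_0$.
\end{proof}

We use the interior estimate of Fern\'andez-Real and Ros-Oton \cite{fr1} in the
following weak form. There is $\delta_0>0$ such that, for $z,z'\in Q_{1/2}$,
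\begin{equation}\label{eq:linear}
|w(z)-w(z')|\le C\|z-z'\|^{1+\delta_0}
\big(\|w\|_{L^\infty(S_1)}+\|Hw\|_{L^\infty(Q_1)}\big).
\end{equation}
Suppose that $|w|\le R+|x|^s$ in $S_R$, with $R\ge2$. Setting $w=0$ for $|x|^s\ge2R$
changes $Hw$ by at most $C/R$ in $Q_R$. Hence, by scaling,
\begin{equation}\label{eq:osc}
\osc_{Q_1}w\le CR^{-\delta_0}+CR^2\|Hw\|_{L^\infty(Q_R)}.
\end{equation}
In particular, Lipschitz solutions of $Hw=0$ in $\{t\le0\}$ are constant.

\subsection{Barriers}
Let $\phi_R(x)=(R^2-|x|^2)_+^s$, $\phi=\phi_1$ and $\varrho(x)=(|x|-1)_+^s$.

\begin{lemma}\label{lem:barrier}
There are $c_0,c_1,c_2>0$, depending only on $L$, such that the following hold at any
$x\in B_R$, where $1/2\le R\le1$ and $\tau=\phi_R(x)$.
\begin{enumerate}
\item $L\phi_R=c_0$, and $L\phi_R^{1+\gamma}\le2c_0-c_1\gamma\tau^{\gamma-1}$ for
$0<\gamma\le1$.
\item If $s\le1/2$ and $0<\eta\le1/2$, then
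$L\phi_R^{1-\eta}\le c_0\tau^{-\eta}+c_2\eta\tau^{-1-\eta}$.
\item If $W$ vanishes outside $B_R$, is smooth near $x$ and $W(x)>\delta\ge0$, then
$L(W-\delta)^+\le LW-c_1\delta\tau^{-2}$.
\end{enumerate}
Moreover, let $\Psi$ be concave, increasing and smooth on $(0,\infty)$, with
$\Psi(0^+)=\Psi(0)=0$. At points where $\varsigma=\varrho(x)$ is positive and small,
\begin{equation}\label{eq:exterior}
L\Psi(\varrho)\ge-C\Psi'(\varsigma)|\log\varsigma|
+c\big(\Psi(\varsigma)-\varsigma\Psi'(\varsigma)\big)\varsigma^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
On each line through $x$, the function $\phi_R$ has the form $(a^2-(r-r_0)^2)_+^s$.
Where it is positive, its one-dimensional fractional Laplacian is a constant that
depends only on $s$ \cite{ge}. Thus $L\phi_R=c_0$.

By nondegeneracy there is $c>0$ with $\sigma(\{\omega\cdot e\ge c\})\ge c$ for all unit
vectors $e$. Hence
\[
K(\{h:x+h\notin B_R\})\ge c\,(R-|x|)^{-2s}\ge c_1\tau^{-2}.
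\]
Now (1) and (3) follow from the inequalities
\begin{align*}
\phi_R^{1+\gamma}&\ge\tau^{1+\gamma}+(1+\gamma)\tau^\gamma(\phi_R-\tau)
+\gamma\tau^{1+\gamma}\one_{B_R^c},\\
(W-\delta)^+&\ge W-\delta+\delta\one_{B_R^c},
\end{align*}
which are equalities at $x$.

For (2), put $y=\phi_R(x+h)/\tau$ and $d=\tau^{1/s}$. We have
\[
y^{1-\eta}\ge y-\eta y\log y\ge1+(1-\eta)(y-1)-C\eta|y-1|^{3/2}
\]
and $|y-1|\le2\min\{|h|/d,(|h|/d)^s\}$. Since $3s/2<2s<3/2$, it follows that
$\int|y-1|^{3/2}K(dh)\le C\tau^{-2}$. This gives (2).

For \eqref{eq:exterior}, write $x=(1+d)e$ and $P(y)=(y\cdot e-1)_+^s$. Then $LP(x)=0$,
because $r_+^s$ is $s$-harmonic on the positive half line. From
$0\le|x+h|-(x+h)\cdot e\le C\min\{|h|^2,|h|\}$ we get
\[
0\le(\varrho-P)(x+h)\le C\min\{|h|^{2s},|h|^s\},
\]
and the better bound $Cd^{s-1}|h|^2$ for $|h|\le d/2$. Hence
$L\varrho(x)\ge-C|\log d|$. Also $K(\{h:x+h\in B_1\})\ge cd^{-2s}$ for small $d$. We
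conclude with the tangent line inequality for $\Psi$, as in (1).
\end{proof}

\subsection{The product estimate}
The next lemma is the classical decomposition of a random walk at its maximum
\cite{sa}, \cite[Chapter XII]{fe}, with a Borel set in place of a half line. We claim no
novelty for it.

\begin{lemma}\label{lem:walk}
Let $Y_0=0,Y_1,\dots$ be a random walk in $\R^{N+1}$. For a Borel set $E$, put
$\pi_0(E)=1$ and $\pi_n(E)=\mathbb P(Y_1,\dots,Y_n\in E)$. Then, for $0<\zeta<1$,
\[
\Big(\sum_{n\ge0}\zeta^n\pi_n(E)\Big)\Big(\sum_{n\ge0}\zeta^n\pi_n(E^c)\Big)
\le\frac1{1-\zeta}.
\]
\end{lemma}

\begin{proof}
For $0\le l\le n$, consider the event that $Y_l-Y_j\in E$ for $0\le j<l$ and
$Y_j-Y_l\notin E$ for $l<j\le n$. Reversing the order of the first $l$ steps shows that
its probability is $\pi_l(E)\pi_{n-l}(E^c)$. The events of indices $l<l'$ are disjoint,
since they disagree about $Y_{l'}-Y_l$. Thus $\sum_l\pi_l(E)\pi_{n-l}(E^c)\le1$. Multiply
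by $\zeta^n$ and sum.
\end{proof}

\begin{proposition}\label{prp:product}
Let $u,v$ be Borel functions with $0\le u\le A_1R$ and $0\le v\le A_2R$ in $S_R$, and
\[
Hu\le A_1/R-\beta uv^2,\qquad Hv\le A_2/R\qquad\text{in }Q_R .
\]
Then $\beta uv^3\le CA_1A_2$ a.e. in $Q_{R/2}$, where $C$ depends only on $L$.
\end{proposition}

\begin{proof}
By scaling we take $A_1=A_2=R=1$. Let $\chi\ge0$ be smooth and bounded in $\{t\le0\}$,
equal to $0$ in $Q_{1/2}$ and to $1$ outside $Q_{3/4}$. For $m>0$ put
\[
U=(u-\chi)^+,\qquad V=(v-\chi-m)^+,\qquad E=\{V>0\},\qquad q=\beta m^2,
\]
with $U=V=0$ for $t\le-1$. On $E$ we have $\beta uv^2\ge qU$. By Lemma \ref{lem:kato},
$HU\le C-qU\one_E$ and $HV\le C$ in $\{t<0\}$. Therefore
\[
(H+q+1)U\le C+qU\one_{E^c},\qquad (H+q+1)V\le C+qV\one_E .
\]
Let $\rho$ be an independent exponential time of rate $q+1$. Put $Y_1=(X_\rho,-\rho)$ and
$\zeta=q/(q+1)$. By \eqref{eq:duhamel}, for a.e. $z$,
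\[
U(z)\le\frac C{q+1}+\zeta\,\mathbb E\,(U\one_{E^c})(z+Y_1),
\]
and the same holds for $V$ with $E$ in place of $E^c$. Since $Y_1$ has a density, we can
iterate. For the walk with steps distributed as $Y_1$ we get
\[
U(z)\le\frac C{q+1}\sum_n\zeta^n\pi_n\big((E-z)^c\big),\qquad
V(z)\le\frac C{q+1}\sum_n\zeta^n\pi_n(E-z).
\]
Lemma \ref{lem:walk} gives $UV\le C/(q+1)$. Thus $\beta m^2u(v-m)^+\le C$ a.e. in
$Q_{1/2}$, simultaneously for all rational $m>0$. Let $m\to v(z)/2$.
\end{proof}

Applying this to pairs of components, we see that solutions of $(P)_\beta$ with uniformly
bounded $u_i$ and $f_i$ satisfy locally, with $\kappa$ independent of $\beta$,
\begin{equation}\label{eq:overlap}
u_iu_j^3\le\eps^4,\qquad u_ju_i^3\le\eps^4\qquad(j\ne i),\qquad
\eps:=(\kappa/\beta)^{1/4}.
\end{equation}
If $u_i\le\eps$, then $u_iu_j^2=u_i^{1/3}(u_iu_j^3)^{2/3}\le\eps^3$. If $u_i\ge\eps$, then
$u_iu_j^2\le\eps^8u_i^{-5}\le\eps^5u_i^{-2}$. So \eqref{eq:overlap} implies
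\begin{equation}\label{eq:absorption}
\beta u_iu_j^2\le4\kappa\,g_\eps(u_i),
\end{equation}
which proves \eqref{eq:g}.

\section{Liouville type results}

We prove two rigidity statements, one for the scalar inequality and one for the system.
The first needs a comparison argument.

\begin{lemma}\label{lem:compare}
Let $\psi\ge0$ be continuous with compact support in $\R^N\times[0,T]$, and smooth where
it is positive. Let $\Theta,F,\kappa\ge0$ be constants. Let $u\ge0$, and suppose that near
the support of $\psi$ the function $u$ is continuous and satisfies
$Hu\ge-\Theta u-F-\kappa g_\eps(u)$. If $u\ge\psi$ at $t=0$ and
\begin{equation}\label{eq:sub}
H\psi+\Theta\psi+F+\kappa\eps(\psi+\eps/2)^{-2}<0
\end{equation}
in $\{\psi>0\}$, then $u>\psi-\eps/2$.
\end{lemma}

\begin{proof}
At a first contact point we would have $t>0$ and $\psi=u+\eps/2>0$. Lemma
\ref{lem:kato}(2), applied to $-u$, then contradicts \eqref{eq:sub}.
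\end{proof}

When the absorption is weak, a positive bump can be carried along with velocity $b$.

\begin{lemma}\label{lem:invade}
Let $\mu,T,b_0>0$. There are $\kappa_0,\eps_0,m>0$, depending only on these and on $L$,
with the following property. Let $\eps<\eps_0$ and let $b\in\R^N$ satisfy
\[
|b|\le b_0\ \text{ if }s>\tfrac12,\qquad
|b|\le\frac{c_1}{24}\,\frac{\eps^{1/s-2}}{|\log\eps|}\ \text{ if }s\le\tfrac12 .
\]
Let $u\ge0$, and suppose that near $\{|x-bt|\le1,\ 0\le t\le T\}$ it is continuous and
satisfies $Hu\ge-\kappa_0(1+g_\eps(u))$. If $u(\cdot,0)\ge\mu\phi$, then
$u(x,t)\ge m\phi(x-bt)-\eps$ for $0\le t\le T$.
\end{lemma}

\begin{proof}
We may assume $\mu\le1/2$. Fix $\gamma\in(0,1/2]$, with $\gamma<2-1/s$ if $s>1/2$. Put
$\eta=1/|\log\eps|$, $\tau=\phi(x-bt)$ and
\[
\Phi=\tau^{1+\eta}+\tau^{1+\gamma},\qquad m(t)=\tfrac\mu2e^{-\lambda t},\qquad
\psi=m(t)(\Phi-2\eps)^+ .
\]
Since $\Phi\le2\tau$, we have $\psi\le u$ at $t=0$, and $\tau>\eps$ wherever $\psi>0$. For
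$\tau\ge\eps$ we have $\tau^\eta\ge1/3$, hence $\Phi\ge\tau/3$. By Lemma \ref{lem:barrier},
in $\{\psi>0\}$,
\[
\frac{H\psi}{m(t)}\le-\lambda(\Phi-2\eps)
+\Big[8|b|\tau^{1-1/s}+4c_0-\frac{c_1\eta}{3\tau}-c_1\gamma\tau^{\gamma-1}\Big]
-\frac{2c_1\eps}{\tau^2}.
\]
If $s\le1/2$, the third term in the bracket absorbs the first, because $\tau>\eps$. If
$s>1/2$, the fourth does so for small $\tau$. In both cases the bracket is bounded above,
and it is at most $-1$ for $\tau\le\tau_0$, where $\tau_0\in(0,1)$ depends only on $L$ and
$b_0$. For $\tau\ge\tau_0$ and small $\eps$ we have $\Phi-2\eps\ge\tau_0/4$. So we can fix
$\lambda$, independent of $\eps$, such that in $\{\psi>0\}$
\[
H\psi\le-m(T)(1+2c_1\eps\tau^{-2}),\qquad \psi+\eps/2\ge m(t)\Phi\ge m(T)\tau/3 .
\]
Then \eqref{eq:sub} holds with $\Theta=0$ and $F=\kappa=\kappa_0$ small. Thus
$u\ge m(T)\Phi-\eps$, and the lemma follows with $m=m(T)/3$.
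\end{proof}

\begin{proposition}\label{prp:scalar}
Let $R_n\to\infty$, $\kappa_n\to0$ and $\eps_n>0$. Let $w_n\ge0$ be $1$-Lipschitz in
$Q_{R_n}$, with
\[
|w_n(z)-w_n(0)|\le\|z\|\ \text{ in }S_{R_n},\qquad
|Hw_n|\le\kappa_n\big(1+g_{\eps_n}(w_n)\big)\ \text{ in }Q_{R_n}.
\]
If $s>1/2$, or if the $w_n$ do not depend on $t$, then $\osc_{Q_1}w_n\to0$.
\end{proposition}

\begin{proof}
We may pass to subsequences. Note that $g_\eps(w)\le1/(w+\eps)$. If $w_n(0)\to\infty$ or
$\inf\eps_n>0$, then $Hw_n\to0$ locally uniformly, and we apply \eqref{eq:osc} to
$w_n-w_n(0)$.

So assume that $\eps_n\to0$ and $w_n\to w$ locally uniformly in $\{t\le0\}$, with
$w\not\equiv0$. Then $w$ is Lipschitz and $Hw=0$ in $\{w>0\}$. It suffices to show that
$Hw=0$ everywhere. Below we use fixed rescalings $w_n(z_0+r\cdot z)/r$, which change
$\kappa_n$ and $\eps_n$ only by constant factors.

Let $s>1/2$, and let $w(x_0,t_0)>0$ with $t_0<0$. After rescaling, $w_n\ge\mu>0$ on
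$B_1(x_0)\times\{t_0\}$ for large $n$. Lemma \ref{lem:invade}, with arbitrary $b$, gives
$w>0$ in $\R^N\times(t_0,0]$. Hence there is $t_*\in[-\infty,0)$ such that $w=0$ for
$t\le t_*$ and $w>0$ for $t>t_*$. So $Hw=0$ for $t\ne t_*$, and also across $t_*$ because
$w$ is continuous.

Now let the $w_n$ be stationary. We show that $w$ has no zero. Take $\tau_0$ and $\Phi$
from the previous proof, with $b=0$, and write $\{\phi\ge\tau_0\}=\overline B_{1-d}$. If $w$
has a zero, rescale so that $w(0)>0$ and a nearest zero is $(1+d/2)e$, with $|e|=1$. Let
\[
\psi=m(\Phi-2\eps_n)^+,\qquad 0<m\le\tfrac14,\qquad 2m<\min_{\overline B_1}w .
\]
The previous computation, with $\lambda=0$, shows that for large $n$ the inequality
\eqref{eq:sub} holds in $\{\psi>0,\ \phi\le\tau_0\}$, with $\Theta=0$ and
$F=\kappa=\kappa_n$. The inequality $w_n>\psi(\cdot-\theta e)-\eps_n/2$ holds for
$\theta=0$. As $\theta$ increases to $d$, a first contact could only occur outside
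$\overline B_1$, where $\phi(\cdot-\theta e)<\tau_0$. Lemma \ref{lem:kato}(2) excludes this.
Taking $\theta=d$ and $n\to\infty$ gives $w((1+d/2)e)>0$, a contradiction.
\end{proof}

The second statement excludes ancient solutions with unbalanced growth.

\begin{proposition}\label{prp:system}
Let $q_1>q_2\ge0$, $\kappa,C_0>0$ and $|e|=1$. There is no pair of nonnegative
$C_0$-Lipschitz functions in $\{t\le0\}$ such that
\begin{gather*}
Hu=-\kappa uv^2,\qquad Hv=-\kappa vu^2,\qquad uv^3\le1,\qquad vu^3\le1,\\
u\ge q_1(x\cdot e)_+^s-C_0,\qquad v\le q_2(x\cdot e)_-^s+C_0 .
\end{gather*}
\end{proposition}

\begin{proof}
We use the following strong minimum principle.
\begin{itemize}
\item[(M)] If $W$ and $HW$ are continuous, and $W\to+\infty$ uniformly as
$x\cdot e\to+\infty$, then $HW<0$ at any global minimum point of $W$.
\end{itemize}
To see this, touch $W$ from below by $\min W+\zeta(x\cdot e)$, where $\zeta$ is smooth and
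bounded, zero on $(-\infty,R]$ and positive beyond, with $R$ large. Then apply Lemma
\ref{lem:kato}(2).

Suppose that the class of pairs in the statement is not empty. Over this class define
\[
U(\xi)=\inf u(\xi e,0),\qquad V(\xi)=\sup v(\xi e,0),\qquad\xi\in\R .
\]
These functions are continuous. The class is invariant under translations orthogonal to $e$
and backward in time, so every pair satisfies $u\ge U(x\cdot e)$ and $v\le V(x\cdot e)$. By
compactness the infimum is attained, and $U>0$ by (M). The supremum is attained when it is
positive, since $u\le v^{-3}$. Moreover $V(+\infty)=0$, since $v\le u^{-3}$.

Put $W_\lambda(\xi)=U(\xi)-V(\lambda-\xi)$. Then $\liminf_{\xi\to-\infty}W_\lambda\ge0$, and
$W_\lambda\to+\infty$ as $\xi\to+\infty$, locally uniformly in $\lambda$. We claim that
\begin{equation}\label{eq:slide}
W_\lambda\ge0\ \text{ on }[\lambda/2,\infty)\quad\Longrightarrow\quad
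W_\lambda>0\ \text{ on }\R .
\end{equation}
Otherwise $W_\lambda$ has a global minimum point $\xi$ with $0<U(\xi)\le V(\lambda-\xi)$. Let
$(u,v)$ attain $U(\xi)$ and let $(\tilde u,\tilde v)$ attain $V(\lambda-\xi)$. The function
$u(x,t)-\tilde v(\lambda e-x,t)\ge W_\lambda(x\cdot e)$ has a global minimum at $(\xi e,0)$.
Since $K$ is even, (M) gives
\[
(\tilde v\tilde u^2)\big((\lambda-\xi)e,0\big)<(uv^2)(\xi e,0).
\]
Hence $U(\lambda-\xi)<V(\xi)$. Thus $W_\lambda(\xi)\le W_\lambda(\lambda-\xi)<0$. One of these
two points lies in $[\lambda/2,\infty)$, and \eqref{eq:slide} is proved.

The set of $\lambda$ satisfying the hypothesis of \eqref{eq:slide} is closed. It is open by
\eqref{eq:slide}, and it contains all large $\lambda$ because $q_1>q_2$. So it is $\R$, which
means that $\inf U\ge\sup V=:m$. For any pair, $v\le m$ and $Hv+\kappa m^2v\le0$. By
\eqref{eq:duhamel}, $v=0$. Then $Hu=0$ and $u$ is constant, contradicting its growth.
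\end{proof}

\section{$\C^{0,s}$ uniform bounds and the reflection law}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Dividing by $M$ only changes $\beta$, so let $M=1$. By \eqref{eq:absorption} and scaling, it
suffices to consider a single function with
\[
0\le u\le1\ \text{ in }S_1,\qquad |Hu|\le\kappa\big(1+g_\eps(u)\big)\ \text{ in }Q_1,
\]
and to bound, independently of $\eps$, the quantity
\[
A=\sup_{z\in Q_1}(1-\|z\|)\,\ell(z),\qquad
\ell(z)=\sup_{z'\in S_1\setminus\{z\},\ t'\le t}\frac{|u(z)-u(z')|}{\|z-z'\|}.
\]
It is finite by \eqref{eq:linear}. Suppose that $A_n\to\infty$ for some sequence
$(u_n,\eps_n)$. Choose $z_n$ with $(1-\|z_n\|)\ell_n(z_n)\ge A_n/2$, and put
$\rho_n=(1-\|z_n\|)/2$ and $M_n=A_n/\rho_n$. Then $\ell_n\le M_n$ in $Q_{\rho_n}(z_n)$. Some
$z_n'$ in the definition of $\ell_n(z_n)$ gives a quotient at least $M_n/8$. Hence
$r_n=\|z_n-z_n'\|\le8/M_n$, and $R_n=\rho_n/r_n\ge A_n/8$. The functions
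\[
w_n(z)=\frac{u_n(z_n+r_n\cdot z)}{M_nr_n}
\]
satisfy the assumptions of Proposition \ref{prp:scalar}, with $\kappa_n=8\kappa M_n^{-2}$ and
with $\eps_n/(M_nr_n)$ in place of $\eps_n$. But $\osc_{Q_1}w_n\ge1/8$, a contradiction.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $s>1/2$, $k=2$, $a_{12}=a_{21}$ and $f_i=0$, and take nontrivial smooth initial data with
disjoint compact supports. The system is a gradient flow whose initial energy does not depend
on $\beta$. So $\|\bu_\beta(t)-\bu^0\|_{L^2}^2\le Ct$, and both components of a limit $\bu$ are
nontrivial for small $t>0$. By \eqref{eq:absorption}, $Hu_1=0$ in $\{u_1>0\}$.

Move a small closed ball contained in $\{u_1>0\}$, with constant velocity, towards a later point
of $\{u_2>0\}$, until it first meets a zero of $u_1$. Rescale its radius to $1$. The computation
in Lemma \ref{lem:invade} shows that $me^{-\lambda t}(\tau+\tau^{1+\gamma})$ is a subsolution in
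this tube. For small $m$ it stays below $u_1$. Hence $u_1$ grows at least like the $s$-th power
of the distance from that zero, along the inner normal. So no uniform $\C^{0,\alpha}$ bound in
space holds with $\alpha>s$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:law}]
Multiplying $u_1$ by $\sqrt{a_{21}}$ and $u_2$ by $\sqrt{a_{12}}$, we reduce to
$a_{12}=a_{21}=1$. By symmetry it suffices to exclude $p_1>p_2$. We shall construct a pair
forbidden by Proposition \ref{prp:system}.

\smallskip\noindent\textbf{Step 1: approximation.}
A diagonal choice of rescaled solutions gives solutions $\bw_n$ of $(P)_{\beta_n}$ in $Q_{R_n}$,
with $\beta_n,R_n\to\infty$ and $f_{i,n}\to0$ uniformly, which converge locally uniformly to the
profile in the statement. By Theorem \ref{thm:bound} and the global $L^\infty$ bound,
\begin{equation}\label{eq:lip}
|\bw_n(z)-\bw_n(z')|\le C\|z-z'\|\qquad(z\in Q_{R_n},\ z'\in S_{R_n}).
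\end{equation}
We drop the index $n$ from the components. The scale invariant bounds \eqref{eq:overlap} and
\eqref{eq:absorption} hold with a fixed $\kappa$ and $\eps=\eps_n\to0$. For $l\ge3$ we have
$w_l\to0$ locally uniformly, with growth controlled by \eqref{eq:lip}. After cutting off the
components outside a large ball, we can apply Proposition \ref{prp:product} with $A_1$ bounded
and $A_2\to0$. Thus
\begin{equation}\label{eq:third}
w_1w_l^3=o(\eps^4)\qquad\text{locally uniformly, for }l\ge3 .
\end{equation}
Finally, $\tilde w_2=w_2\one_{B_5}$ satisfies $H\tilde w_2\le C_*$ in $B_4\times(-2,0]$, with
$C_*$ independent of $n$.

\smallskip\noindent\textbf{Step 2: barriers.}
Fix $p_2<p_2'<q_2<q_1<p_1'<p_1$ and $0<\gamma<2-1/s$. For $0<\theta\le1/2$ and $-1\le t\le0$,
consider the moving ball $B_1(y(t))$, where $y(t)=(1-\theta-2\theta t)e$. Put
$\tau=\phi(x-y(t))$, $\varsigma=\varrho(x-y(t))$ and
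\[
\psi_1=2^{-s}\big(q_1\tau+(p_1'-q_1)\tau^{1+\gamma}\big),\qquad
\psi_2=p_2'\varsigma+(q_2-p_2')\frac{\varsigma}{1+\varsigma^\gamma}.
\]
Their time derivatives are $O(\tau^{1-1/s})$ and $O(\varsigma^{1-1/s})$. By Lemma
\ref{lem:barrier} there is $\tau_0\in(0,1)$, independent of $\theta$, such that
\[
H\psi_1\le-1\ \text{ where }0<\tau\le\tau_0,\qquad
H\psi_2>C_*\ \text{ where }0<\varsigma\le\tau_0 .
\]
We have $(x\cdot e)_+^s\ge2^{-s}\tau-\theta^s$ and $(x\cdot e)_-^s\le\varsigma+\theta^s$. So we
can fix $\theta$ so small that, for large $n$,
\[
w_1>\psi_1\ \text{ where }\tau\ge\tau_0,\qquad
\tilde w_2<\psi_2\ \text{ where }\varsigma\ge\tau_0 .
\]
For $t\le-3/4$ the ball lies in $\{x\cdot e\ge\theta/2\}$, so $w_1\ge\psi_1$ at these times for
large $n$. At $t=-1$ we also have $\tilde w_2\le\psi_2+\eps$. This follows from uniform
convergence where $x\cdot e\le\theta/2$, and from \eqref{eq:overlap} elsewhere.

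\smallskip\noindent\textbf{Step 3: a contact point.}
Let $\psi=(\psi_1-J\eps)^+$, with $J$ a large constant. Since $\psi_1(0,0)>0$ and
$w_1(0,0)\to0$, there is a first contact point $z_n=(x_n,t_n)$ between $w_1$ and $\psi-\eps/2$.
It has $t_n>-3/4$, $\psi>0$ and $\tau<\tau_0$. By Lemma \ref{lem:kato}(2), Lemma
\ref{lem:barrier}(3) and \eqref{eq:absorption}, at $z_n$
\[
c_1J\tau^{-2}\le C(\psi+\eps/2)^{-2},
\]
with $C$ independent of $J$. If $\psi_1\ge2J\eps$, then $\psi\ge q_1\tau/4$, which is impossible
once $J$ is fixed large enough. Hence $\tau\le C\eps$ and $w_1\le C\eps$ at $z_n$.

For $-1\le t\le t_n$ we have $w_1\ge\psi_1-C\eps$. By \eqref{eq:overlap}, the other components
are at most $\eps$ where $\tau\ge C\eps$. By \eqref{eq:lip}, they are at most $C\eps$ in the whole
closed ball. It follows that $\tilde w_2\le\psi_2+C\eps$ for $-1\le t\le t_n$. Indeed, a positive
maximum of the difference would be attained where $t>-1$ and $0<\varsigma<\tau_0$, and Lemma
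\ref{lem:kato}(2) excludes this.

\smallskip\noindent\textbf{Step 4: blow up at scale $\eps$.}
By \eqref{eq:lip}, a subsequence of $\eps^{-1}\bw_n(z_n+\eps\cdot z)$ converges to a Lipschitz
solution $(u,v,v_3,\dots,v_k)$ of $(P)_\kappa$ in $\{t\le0\}$, with $f_i=0$. The rescaled ball has
radius $\eps^{-1/s}\to\infty$ and speed $2\theta\eps^{2-1/s}\to0$, and its boundary stays at
bounded distance from the origin. So it converges to a fixed half space, with inner normal $e'$.
Step 3 gives
\[
u\ge q_1(x\cdot e')_+^s-C,\qquad v\le q_2(x\cdot e')_-^s+C .
\]
By (M) we have $u>0$, so \eqref{eq:third} forces $v_l=0$ for $l\ge3$. Also $uv^3\le1$ and
$vu^3\le1$ by \eqref{eq:overlap}. This contradicts Proposition \ref{prp:system}.
\end{proof}

\section{Frozen interfaces}

In this section $s\le1/2$. The key point is that a front can recede only very slowly. Unlike
Lemma \ref{lem:invade}, the next lemma does not require $\kappa$ to be small.

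\begin{lemma}\label{lem:persist}
Let $\mu,T,\kappa>0$ and $\Theta\ge0$, and let $0<\vartheta<\vartheta_s$ if $s<1/2$. There are
$m,C>0$ such that the following holds for small $\eps$, with
\[
\nu=C/|\log\eps|\ \text{ if }s=\tfrac12,\qquad \nu=\eps^{4\vartheta}\ \text{ if }s<\tfrac12 .
\]
Let $u\ge0$ be bounded and continuous in $\R^N\times[0,T]$, with $u(\cdot,0)\ge\mu\phi$ and
$Hu\ge-\Theta u-\kappa g_\eps(u)$ in $B_1\times(0,T]$. Then
\[
u(x,t)\ge m\big(1-(1+T)\nu-|x|^2\big)_+^s-C\eps\qquad\text{for }0\le t\le T .
\]
\end{lemma}

\begin{proof}
Fix $\gamma\in(0,1/4]$, with $(1+2\gamma)\vartheta<\vartheta_s$ if $s<1/2$. For a constant $J\ge2$,
to be chosen last, set
\[
\begin{cases}
\alpha=1,\quad\eta=\log J/|\log\eps|,\quad\nu=4c_2\eta&\text{if }s=1/2,\\
\alpha=J\eps^{1/2},\quad\eta=1/2&\text{if }s<1/2 .
\end{cases}
\]
In both cases $\alpha\eps^{-\eta}=J$. For small $\eps$ we also have $\alpha\le1$, $\eta\le1/2$ and
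$\alpha\nu^{-s\eta}\le2$. Put $\tau=(1-(1+t)\nu-|x|^2)_+^s$ and
\[
\Phi=\alpha\tau^{1-\eta}+\tau+\tau^{1+\gamma},\qquad m(t)=\tfrac\mu4e^{-\lambda t},\qquad
\psi=m(t)(\Phi-J\eps)^+ .
\]
Where $\tau>0$ we have $\phi\ge\max\{\tau,\nu^s\}$, hence $\Phi\le4\phi$. So $\psi\le u$ at $t=0$.

Since $\partial_t\tau=-s\nu\tau^{1-1/s}$, Lemma \ref{lem:barrier} gives, in $\{\psi>0\}$,
\begin{align*}
\frac{H\psi+\Theta\psi}{m(t)}\le{}&
\Big[c_2\alpha\eta\tau^{-1-\eta}-\frac s2\nu\alpha\tau^{1-1/s-\eta}
-\frac{c_1\gamma}2\tau^{\gamma-1}\Big]\\
&+\Big[4c_0\tau^{-1/2}-\frac{c_1\gamma}2\tau^{\gamma-1}-(\lambda-\Theta)(\Phi-J\eps)\Big]
-\frac{c_1J\eps}{\tau^2}.
\end{align*}
The first bracket is nonpositive. If $s=1/2$, its first two terms cancel. If $s<1/2$, the second
term absorbs the first for $\tau\le c\,\eps^{\vartheta/\vartheta_s}$. For larger $\tau$ the third
term does, because $\alpha=J\eps^{1/2}=o(\tau^{\gamma+1/2})$ there, by the choice of $\gamma$.

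Let $\lambda\ge\Theta$. The second bracket is nonpositive for $\tau\le\tau_0$, where $\tau_0$
depends only on $L$ and $\gamma$. For $\tau\ge\tau_0$ and small $\eps$ we have
$\Phi-J\eps\ge\tau_0/2$. So this bracket is nonpositive everywhere, for a choice of $\lambda$ that
is independent of $J$ and $\eps$. Thus
\[
H\psi+\Theta\psi\le-c_1m(T)J\eps\tau^{-2}\qquad\text{in }\{\psi>0\}.
\]
If $\tau\ge\eps$, then $\alpha\tau^{1-\eta}\ge J\eps$ and $\psi\ge m(T)\tau$. Hence
$\psi+\eps/2\ge\min\{m(T),1/2\}\,\tau$ everywhere. We can now fix $J$ so large that \eqref{eq:sub}
holds with $F=0$. Lemma \ref{lem:compare} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frozen}]
Let $\Theta$ be a Lipschitz constant for all the $F_i$. Fix $i$, a time $T$ and a ball $B$ with
$\overline B\subset\Omega_i$. We drop the index $\beta$. For $t<0$ set $u_i=1$ and $u_j=0$,
$j\ne i$. At $t=0$ the function $u_i$ can only jump down, and $u_j$ does not jump in $\Omega_i$.
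Therefore, in $\Omega_i\times(-\infty,T]$,
\begin{equation}\label{eq:pair}
Hu_i\le C-\beta a_{ij}u_iu_j^2,\qquad Hu_j\le C-\beta a_{ji}u_ju_i^2 .
\end{equation}
By Proposition \ref{prp:product}, the bounds \eqref{eq:overlap} and \eqref{eq:absorption} hold in
$B\times[0,T]$ for this $i$. After rescaling $B$ to $B_1$, Lemma \ref{lem:persist} gives
$u_i\ge c>0$ on the concentric half ball, for $0\le t\le T$ and large $\beta$. There
\eqref{eq:overlap} yields
\[
u_j\le C/\beta\quad(j\ne i),\qquad |Hu_i-F_i(u_i)|\le C/\beta .
\]
So the functions $u_i$ are equicontinuous at each point of $\Omega_i\times[0,\infty)$. For $t>0$ this
follows from \eqref{eq:linear}. At $(x_0,0)$ it follows by comparison with
$u_i^0(x_0)\pm(\delta+\chi(x)+C_\delta t)$, where $\chi\ge0$ is smooth, $\chi(x_0)=0$ and $\chi=1$
outside a small ball. The Ascoli--Arzel\`a theorem gives the subsequence. If the $\Omega_j$ cover
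almost all of $\R^N$, the equation passes to the limit by dominated convergence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fail}]
Take data with $\Omega_2=B_\rho$, $\Omega_1=\R^N\setminus\overline B_\rho$ and $u_1^0=1$ outside
$B_{2\rho}$. Let $u^\rho$ be the first component of a limit given by Theorem \ref{thm:frozen}. Then
$u^\rho(0,t)=0$ for all $t$.

By the same equicontinuity, along a sequence $\rho\to0$ the functions $1-u^\rho$ converge locally
uniformly in $\{x\ne0,\ t\ge0\}$ to a bounded function $w$ with $w(\cdot,0)=0$. Extended by zero to
$t<0$, it solves $Hw=0$ in $\{x\ne0\}$. The axis is removable. Indeed, for a test function $\varphi$
and a cutoff $\zeta$ equal to $1$ near the origin,
\[
\big\|(L-\partial_t)\big(\varphi\,\zeta(x/r)\big)\big\|_{L^1}\le Cr^{N-2s}\to0
\qquad\text{as }r\to0 .
\]
Hence $w=0$ by \eqref{eq:duhamel}. A diagonal choice of $\rho$ and $\beta$ gives the sequence.
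\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Set $u_j(x,t)=u_j^0(x)$ for $t<0$. The data are segregated and each $Lu_j^0$ is bounded above, so
\eqref{eq:pair} holds in the whole space-time. Hence so do \eqref{eq:overlap} and
\eqref{eq:absorption}. In particular $u_1>\max_{j\ne1}u_j$ wherever $u_1>\eps$.

For (1), apply Lemma \ref{lem:persist}. Here $\nu$ is comparable to $\nu_\beta$, and
$\nu^s/\eps\to\infty$. So $u_1\ge m\nu^s-C\eps>\eps$ for $|x|^2\le1-(2+T)\nu$ and large $\beta$.

For (2), let $u_1^0=\phi$. The argument of Lemma \ref{lem:kato}(1), applied to $\phi-\delta$ with
$\delta\to0$, shows that $L\phi\le c_0$ in $\R^N$. Let $u_2^0=\theta v_0$, where
$v_0\colon\R^N\to[0,1]$ is smooth with bounded derivatives and is positive exactly outside
$\overline B_1$. Then $u_2\le\theta$. In Proposition \ref{prp:product}, the constant attached to $u_2$
is at most $C\theta$, so \eqref{eq:overlap} holds with $\kappa=C\theta$. Thus
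$Hu_1\ge-C\theta g_\eps(u_1)$.

Fix $\theta$ so small that Lemma \ref{lem:invade} applies with $\mu=T=1$. Any velocity with
\[
|b|\le\nu:=\frac{c_1}{24}\,\frac{\eps^{1/s-2}}{|\log\eps|}
\]
is allowed. Given $|x|\le1+\nu/2$, choose such a $b$ with $|x-b|\le1-\nu/2$. For large $\beta$ we get
$u_1(x,1)\ge m(\nu/2)^s-\eps>\eps$. Since $\nu\ge c\,\nu_\beta$, the proof is complete.
\end{proof}

\end{document}
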